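\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\newcommand{\bF}{\mathbb F}\newcommand{\bG}{\mathbb G}\newcommand{\bP}{\mathbb P}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\fM}{\mathfrak M}
\newcommand{\RG}{\mathrm{R}\Gamma}\newcommand{\oRG}{\overline{\mathrm{R}\Gamma}}
\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\gr}{\mathrm{gr}}\newcommand{\dR}{\mathrm{dR}}\newcommand{\Hdg}{\mathrm{Hdg}}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}\newtheorem{lm}[thm]{Lemma}\newtheorem{cor}[thm]{Corollary}
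\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Hodge-to-de Rham differentials of liftable varieties]{Differentials in the Hodge-to-de Rham spectral sequence of a liftable variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which differentials $d_r^{i,j}$ of the Hodge-to-de Rham spectral sequence can be non-zero on a smooth proper variety in characteristic $p$ that lifts to the Witt vectors. Besides the theorem of Deligne and Illusie there is exactly one constraint, a new vanishing theorem in total degrees $\le 2p-2$. Every other differential occurs on a liftable smooth projective variety of dimension $i+j+1$. In particular, in dimension $N$ with $p<N<2p$ the spectral sequence always degenerates at $E_{N-p+2}$, and in general no earlier, while for $N\geq 2p$ even $d_N$ can be non-zero.
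\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The main results.}
Let $X_0$ be a smooth proper variety over a perfect field $k$ of characteristic $p>0$. Consider its Hodge-to-de Rham spectral sequence
\[
E_1^{i,j}=H^j(X_0,\Omega^i)\Rightarrow H^{i+j}_{\dR}(X_0/k),\qquad d_r^{i,j}:E_r^{i,j}\to E_r^{i+r,j-r+1}.
\]
If $X_0$ lifts to $W_2(k)$, then $d_r^{i,j}=0$ for $i+j<p$ by Deligne and Illusie \cite{DI}. Petrov \cite[Theorem 1.1]{Pe} showed that this bound cannot be raised. He found a projective variety of dimension $p+1$, liftable to $W(k)$, on which some differential leaving total degree $p$ is non-zero. His proof produces a differential in the conjugate spectral sequence and then counts dimensions, so it does not locate $i$, $j$ or $r$. When no lift is required, Cheng \cite{Ch} has recently shown that every $d_r^{i,j}$ with $r\le j+1$ and $(i,j)\ne(0,0)$ can be non-zero.

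We give the complete answer for varieties that lift to $W(k)$.

\begin{thm}\label{main}
Let $i,j\geq 0$ and $1\le r\le j+1$. The following are equivalent.
\begin{enumerate}
\item[(a)] $d_r^{i,j}\neq 0$ on the special fiber of some smooth proper formal scheme over $W(k)$.
\item[(b)] $d_r^{i,j}\neq 0$ on the special fiber of some smooth projective scheme over $W(k)$ with geometrically connected fibers of dimension $i+j+1$.
\item[(c)] $i+j\geq p$, and at least one of the following holds:
\[
r=1,\qquad i\geq p-1,\qquad j\geq p+r-1,\qquad i+j\geq 2p-1 .
\]
\end{enumerate}
\end{thm}

For instance, in the degree $i+j=p$ of Petrov's example, the differentials that occur are all the $d_1^{i,p-i}$ and a single higher one, namely $d_2^{p-1,1}$ from $H^1(\Omega^{p-1})$ to $H^0(\Omega^{p+1})$. By Serre duality the theorem also settles the question in each fixed dimension. In particular it gives the optimal page of degeneration.

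\begin{cor}\label{page}
Let $N>p$. The largest $r$ such that $d_r\ne 0$ on some smooth proper $N$-dimensional variety that lifts to $W(k)$ is $N-p+1$ if $N<2p$, and is $N$ if $N\geq 2p$.
\end{cor}

\subsection{The vanishing theorem.}
The implication (a)$\Rightarrow$(c) is proved in Section \ref{s:vanishing} using Breuil--Kisin cohomology modulo $p$. The filtered comparison theorem of Li and Liu \cite{LL} shows that its Frobenius twist is constant modulo $u^p$. We combine this with a bound on $u$-torsion, in the spirit of \cite{LL2}. The argument uses the lift to $W(k)$, and we do not decide whether a lift to $W_2(k)$ suffices.

\subsection{Liftable varieties with a prescribed differential.}
As in \cite{ABM,Pe}, we construct smooth stacks and approximate them by projective schemes. We work with \emph{symbols}, which are essentially products of classes of torsors under finite flat group schemes. In Section \ref{s:symbols} we show that symbols can be killed, or identified with one another, without side effects. The construction resembles the nilmanifolds of Bigalke and Rollenske \cite{BR} and their analogs in \cite{Ch}.

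It then suffices to find, one step at a time, a symbol in $\Fil^a$ that is cohomologous to a symbol in $\Fil^{a+1}$. For small $a$ we use a Shimura curve (Section \ref{s:low}) together with a relation in the cohomology of Heisenberg groups (Section \ref{s:heisenberg}). That relation rests on the Steenrod operation which underlies \cite{Pe}. For $a\ge p$ we use a hypergeometric $p$-form on $\overline M_{0,p+4}$ that acquires an extra zero in characteristic $p$ (Section \ref{s:high}). Section \ref{s:assembly} joins the steps.

\subsection*{Notation.}
We write $W=W(k)$. For a smooth Artin stack $X$ over $W$, $X_0$ is its special fiber and $\RG(X)$ is the Hodge-filtered de Rham cohomology complex of $X_0/k$, see \cite{ABM}. Its reduced version is $\oRG(X)$. We put $H^n(X,\Fil^w)=H^n(\Fil^w\RG(X))$ and $H^n_{\Hdg}(X)=\bigoplus_w H^{n-w}(X_0,L\Omega^w)$, and call $w$ the \emph{weight}. The one-dimensional filtered space of weight $w$ is $k(w)$. The Bockstein homomorphism of the lift modulo $p^2$ is $\beta$. Pullbacks are often omitted from the notation.

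\section{Vanishing of differentials in degrees at most $2p-2$}\label{s:vanishing}

Let $X$ be a smooth proper formal scheme over $W$, and let $\varphi$ be the Frobenius of $k[[u]]$.

\begin{lm}\label{model}
There is a $k[[u]]$-linear differential $d$ on the modules $L^n=\bigoplus_{w=0}^n H^{n-w}(X_0,\Omega^w)[[u]]$ with the following properties.
\begin{enumerate}
\item The lattices $\fM^n=\bigoplus_w u^{-w}H^{n-w}(X_0,\Omega^w)[[u]]$ form a subcomplex of $L[1/u]$, and $L$ is quasi-isomorphic to $\varphi^*\fM$.
\item $d=A+u^pB$, where $A$ has coefficients in $k$ and $B$ preserves $L$. The complex $(L/u,A)$, filtered by $w$, represents $\RG(X)$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\Delta$ be the prismatic cohomology of $X$ over $(W[[u]],(u-p))$, reduced modulo $p$, and let $N^\bullet$ be the Nygaard filtration on $\varphi^*\Delta$. Then $N=\bigoplus_{a\in\bZ}N^a$ is a graded complex over $R=k[[u]][t,x]/(tx-u)$. Here $t$ acts by the transition maps and $x$ by $u:N^a\to N^{a+1}$. By \cite[\S15]{BS}, each $N^a$ is perfect over $k[[u]]$, and $N^a=\varphi^*\Delta$ for $a\le0$. For $a\geq\dim X_0$ the divided Frobenius identifies $N^a$ with $\Delta$, compatibly with $x$. So $N$ is perfect over the regular ring $R$.

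By the filtered comparison theorem of \cite[\S4]{LL}, the base change of $N^\bullet$ to the divided power algebra $k\langle u\rangle$ is the Hodge-filtered derived de Rham cohomology of $X_0$ over $k[[u]]$. By the K\"unneth formula this is $\RG(X)\otimes_k k\langle u\rangle$. Pass to the quotient $k[u]/u^p$. We find that $N/x^p$ is the base change of the Rees complex of $\RG(X)$ along $k[t]\to R/x^p=k[t,x]/x^p$.

Choose minimal graded free models of $N$ and of this Rees complex. They become isomorphic over $R/x^p$, and we lift the resulting bases to $R$. The degree zero part of the model of $N$ is the required $L$. Its degree $a$ part is $u^a\fM$ for $a\gg0$.
\end{proof}

\begin{thm}\label{vanishing}
If $r\geq2$, $i\le p-2$, $j\le p+r-2$ and $i+j\le 2p-2$, then $d_r^{i,j}=0$ on $X_0$.
\end{thm}

\begin{proof}
Put $n=i+j$. Let $T$ and $T'$ be the torsion submodules of $\fM^{n+1}/d\fM^n$ and $L^{n+1}/dL^n$. They are the torsion submodules of the cohomology in degree $n+1$, so $T'\simeq\varphi^*T$. Thus if $T\simeq\bigoplus k[u]/u^{a_\nu}$, then $T'\simeq\bigoplus k[u]/u^{pa_\nu}$.

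The inclusion $L\subset\fM$ induces a map $\iota:T'\to T$. Its kernel is killed by $u^n$, because $u^n\fM^n\subset L^n$. So the largest exponent $a$ satisfies $pa\le a+n$, whence $a\le2$. The kernel of $u\iota:T'\to uT$ is killed by $u^{2p-1}$. Its image therefore has dimension at least $\dim u^{2p-1}T'=\dim uT$. Hence
\begin{equation}\label{torsion}
uT=u\,\iota(T').
\end{equation}

Suppose that $d_r^{i,j}\ne0$. Then the filtered complex $(L/u,A)$ has a direct summand with basis $c,z$, where $Ac=z$, $c$ has degree $n$ and weight $i$, and $z$ has weight $i+r$. The coordinate functionals of this summand satisfy $z^*A=c^*$ and $c^*(\fM^n)\subset u^{-i}k[[u]]$.

Put $g=\min(i+r,p)$. Then $u^{-g}dc=u^{-g}z+u^{p-g}Bc$ lies in $\fM^{n+1}$ and defines an element of $T$. By (\ref{torsion}) we can write $dc=u^gl+u^{g-1}dm$ with $l\in L^{n+1}$ and $m\in\fM^n$. Applying $z^*$ gives
\[
1+u^pz^*(Bc)=u^gz^*(l)+u^{g-1}c^*(m)+u^{g-1+p}z^*(Bm).
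\]
The four hypotheses say exactly that $g\geq i+2$ and $g\geq n-p+2$. As $u^nm\in L^n$, the right side is divisible by $u$. This is a contradiction.
\end{proof}

\section{Preliminaries on stacks and finite flat group schemes}\label{s:prelim}

From now until Subsection \ref{ss:end} we take $k=\overline{\bF}_p$. We fix an integer $n\geq p$ and put $m=n+1$. We also fix $q=p^f$ with $f\geq m+5$.

\subsection{Approximation by projective schemes.}
A connected smooth Artin stack over $W$ is \emph{admissible} if it receives a finite flat surjection from a projective $W$-scheme. This class is stable under products and projective bundles. It is also stable under passing to a gerbe, banded by a finite flat commutative group scheme, that splits on a finite flat cover. All gerbes below are of this kind.

A map of filtered complexes $K\to K'$ is \emph{$d$-pure} if, for some map $K'\to K''$, the cone of $\gr K\to\gr K''$ lies in degrees $\geq d$. Split injections are $d$-pure. Taking pushouts shows that $d$-pure maps are stable under composition, and under passing to the cones of a map $E\to K$ and of its composite with $K\to K'$.

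The vanishing of $d_r^{i,n-i}$ depends only on the groups $H^n(\Fil^i/\Fil^a)$. So an $m$-pure map preserves the non-vanishing of $d_r^{i,n-i}$.

\begin{lm}[cf. {\cite[Theorem 1.2]{ABM}}]\label{approx}
Let $\cX$ be admissible, let $\cE$ be a vector bundle on $\cX_0$, and let $d\geq1$. There is a connected smooth projective $W$-scheme $X$ of relative dimension $d$ with a map to $\cX$, such that $\RG(\cX)\to\RG(X)$ is $d$-pure and $H^d(\cX_0,\cE)\to H^d(X_0,\cE)$ is injective. If $d=1$ and $\cX$ is smooth over a curve $C$, then $X\to C$ can be taken \'etale over a given finite subset of $C_0$.
\end{lm}

\begin{proof}
Let $V$ be the direct image of $\cO$ from a finite flat cover of $\cX$ by a scheme. Stabilizers act faithfully on the fibers of $V$. So for $e\gg0$ the stack $\cY=\bP((V\oplus\cO)^{\oplus e})$ has trivial stabilizers outside a closed subset of fiberwise codimension $>d$. The norm of an ample line bundle on a finite flat cover of $\cY$ descends to an ample line bundle $A$ on the coarse space. Let $X$ be a general complete intersection of relative dimension $d$, cut out by sections of $A^N$ with $N\gg0$. By Bertini's theorem it is a smooth projective scheme, and the last assertion holds.

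The \v Cech nerve of a finite flat cover of $\cY_0$ consists of projective Cohen--Macaulay schemes. Hence $H^j(\cY_0,\cF\otimes A^{-N})=0$ for $j<\dim\cY_0$ and $N\gg0$, for any given perfect complex $\cF$ of amplitude $\geq0$. The conormal and Koszul resolutions filter the cone of $L\Omega^i_{\cY_0}\to\Omega^i_{X_0}$ by sums of the complexes
\[
L\Omega_{\cY_0}^{i-a}\otimes A^{-N(a+b)}[a+b],\qquad a\le i,\quad b\le\dim\cY_0-d,\quad a+b\geq1.
\]
So the cohomology of this cone lies in degrees $\geq d-i$. The Koszul resolution treats $\cE$ in the same way. The projective bundle formula for $\cY\to\cX$ finishes the proof.
\end{proof}

\subsection{Gauges and torsors.}
A \emph{gauge} on a smooth formal $W$-scheme $S$ is a vector bundle $M$ on $S^{\mathrm{syn}}\otimes\bF_q$. Its de Rham realization is a sum of filtered bundles with connection $M^{[s]}$ on $S_0$, indexed by $s\in\bZ/f$. The field $\bF_q\subset k$ acts on $M^{[s]}$ through $p^s$th powers. We call $M$ \emph{small} if its weights lie in $\{0,1\}$, with the sign convention of $H^1$ of an abelian scheme.

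We use the following results of \cite{GM} and \cite[Theorems A and B]{MM}. The functor $M\mapsto G_M=\underline{\Hom}(M,\cO)$ is an anti-equivalence from small gauges to $1$-truncated Barsotti--Tate groups with an $\bF_q$-action. For $X$ over $S$,
\[
H^*_{\mathrm{fppf}}(X,G_M)=\Ext^*_{X^{\mathrm{syn}}\otimes\bF_q}(M,\cO).
\]
The sum of the $M^{[s]}$ is the contravariant Dieudonn\'e module of $G_M$. Thus there are horizontal exact sequences
\begin{equation}\label{conj}
0\to F^*\gr^0M^{[s-1]}\xrightarrow{F}M^{[s]}\xrightarrow{V}F^*\Fil^1M^{[s-1]}\to0 .
\end{equation}
On an admissible stack we only use gauges pulled back from smooth projective $W$-schemes. The group schemes are then algebraic by formal GAGA.

A class $x\in\Ext^*(M,\cO)$ has de Rham components $x^{[s]}$ with coefficients in the dual of $M^{[s]}$. They are compatible with products and filtrations. If $M$, $M'$ and $M\otimes M'$ are small, the product of a $G_M$-torsor $x$ and a $G_{M'}$-torsor $x'$ is a $G_{M\otimes M'}$-gerbe $xx'$.

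Let $\delta_s:\bZ/f\to\bZ$ be the indicator function of $s$. Lubin--Tate groups of height $f$ give rank one gauges $L(\delta_s)$ over $W$, of weight $1$ at $s$ and $0$ elsewhere. By tensor products we get $L(\epsilon)$ for every function $\epsilon$. These gauges lift modulo $p^2$. We choose bases of the lines $L(\epsilon)^{[s]}$ compatible with (\ref{conj}) and with tensor products.

A class $x\in\Ext^a(L(\epsilon),\cO)$ is said to have \emph{type} $\epsilon$. Its components are classes $x^{[s]}\in H^a(X,\Fil^{\epsilon(s)})$. In de Rham cohomology we write $x$ for $x^{[0]}$. Torsors of type $0$ are $\bF_q$-torsors.

\begin{lm}\label{hodge}
Let $G=G_M$ be the fiber at a $k$-point of the group attached to a small gauge.
\begin{enumerate}
\item The tautological torsor identifies $H^1_{\Hdg}(BG)$ with $\gr M$. As a bigraded representation of $\bF_q^\times$, $H^*_{\Hdg}(BG)$ is the tensor product of the exterior algebra on $\gr M$ in degree $1$ and the symmetric algebra on $\gr M$ in degree $2$.
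\item If $M=L(\epsilon)$, then $\beta$ is injective on $H^1_{\Hdg}(BG)$.
\item For a $G$-gerbe $B'\to B$ over a smooth $k$-stack there is a spectral sequence
\[
H^a_{\Hdg}(B)\otimes H^b_{\Hdg}(BG)\Rightarrow H^{a+b}_{\Hdg}(B').
\]
It is $H^*_{\Hdg}(B)$-linear and preserves weights. Its transgression on $\gr M$ is given by the class of the gerbe.
\end{enumerate}
\end{lm}

\begin{proof}
The group $G$ is the $p$-torsion of a $p$-divisible group. So its co-Lie complex has the form $[\omega\xrightarrow{p}\omega]$, and the same holds for the Cartier dual $G^\vee$. The cotangent complex of $BG$ is the co-Lie complex shifted by $-1$. Also $H^*(BG,\cO)=\Ext^*_{\cO(G^\vee)}(k,k)$ is computed by Tate's resolution for a complete intersection. This gives (1). The same description shows that $H^1_{\Hdg}$ of the lift to $W_2$ is killed by $p$, which gives (2). Part (3) is the Leray spectral sequence. Its coefficients are constant, because the gerbe is \'etale locally trivial and $BG$ acts trivially on its own cohomology.
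\end{proof}

In what follows a \emph{monomial} is a product of the generators in (1). By (1), the tautological class of type $0$ or $\delta_0$ is non-zero in $\gr^0H^1_{\dR}$ or $\gr^1H^1_{\dR}$ respectively.

\section{Killing symbols}\label{s:symbols}

Put $\gamma=\delta_{-1}+\delta_1+\delta_3$, and let $0\le w\le n$. For $1\le l\le n$ put $L_l=L(\delta_0)$ if $l\le w$ and $L_l=L(0)$ otherwise, and then tensor $L_n$ with $L(\gamma)$.

\begin{definition}
Consider the following data on an admissible stack $X$:
\begin{itemize}
\item small gauges $D_1,\dots,D_n$ and $M_0,\dots,M_n$, such that $M_n=L(0)$ and all $M_0\otimes D_l$ and $M_l\otimes L_l$ are small;
\item maps $\iota_l:M_l\otimes L_l\to M_{l-1}\otimes D_l$;
\item a $G_{M_0}$-torsor $x_0$ and $G_{D_l}$-torsors $x_l$.
\end{itemize}
The $\iota_l$ compose to a map $\bigotimes L_l\to M_0\otimes\bigotimes D_l$. The pullback of $x_0x_1\cdots x_n$ along it has degree $m$ and type $\gamma+w\delta_0$. A finite sum of such classes is a \emph{symbol of weight $w$}.
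\end{definition}

\begin{example}\label{symbols}
(1) A product of $m$ torsors of total type $\gamma+w\delta_0$, one of which has type $0$, is a symbol. Take that torsor as $x_0$, and put the torsors of weight $1$ at $s=0$ next. Define the $M_l$ so that the $\iota_l$ are isomorphisms.

(2) Let $D$ be a small gauge of rank $p$ with $\Lambda^pD\simeq L(\delta_{-1}+p\delta_0+\delta_1)$, and let $\kappa_1,\dots,\kappa_p$ be $G_D$-torsors. Write $\det(\kappa_1,\dots,\kappa_p)$ for the pullback of their product along $\Lambda^pD\to D^{\otimes p}$. Suppose that $x_0$ has type $0$ or $\delta_3$, and that
\[
x_0\cdot\det(\kappa_1,\dots,\kappa_p)\cdot x_{p+1}\cdots x_n
\]
has type $\gamma+w\delta_0$. Then this class is a symbol. Indeed, take $M_l=M_0\otimes\Lambda^lD\otimes L(-l\delta_0)$ for $l\le\min(p,n-1)$, with the comultiplication maps, and continue as in (1). These gauges are small because $\Fil^1D^{[\pm1]}$ has rank one.
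\end{example}

\begin{pr}\label{cone}
Let $z_\nu$ be finitely many symbols of weights $w_\nu$ on an admissible stack $X$. Let $K$ be the cone of the map $\bigoplus_\nu k(w_\nu)[-m]\to\oRG(X)$ defined by the classes $z_\nu^{[0]}$. Then there are an admissible stack $X'$ and an $m$-pure map $K\to\RG(X')$.
\end{pr}

\begin{proof}
We first show the following for a single symbol $z$ of type $\epsilon$.
\begin{quote}
$(*)$ There is an admissible $X'\to X$ such that pullback extends to an $m$-pure map from the cone of $(z^{[s]})_s:\bigoplus_sk(\epsilon(s))[-m]\to\RG(X)$ to $\RG(X')$.
\end{quote}

Index the summands of $z$, and the data defining them, by $g$. We define a tower $X_3\to X_2\to X_1\to X$. Throughout, $1\le l\le n$.
\begin{itemize}
\item $X_1$ classifies $G_{D_{g,l}}$-torsors $a_{g,l}$, $G_{M_{g,0}}$-torsors $\xi_{g,l}$, and trivializations of the gerbes $\xi_{g,l-1}x_{g,l}-\xi_{g,l}a_{g,l}$. Here $\xi_{g,0}=x_{g,0}$.
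\item $X_2$ classifies in addition $G_{L_l}$-torsors $b_l$, $G_{M_{g,l}}$-torsors $\theta_{g,l}$, and trivializations $y_{g,l}$ of $\iota_{g,l}^*(\theta_{g,l-1}a_{g,l})-\theta_{g,l}b_l$. Here $\theta_{g,0}=\xi_{g,n}$.
\item $X_3$ classifies in addition a trivialization $y$ of $(\sum_g\theta_{g,n})b_n$.
\end{itemize}
On $X_2$ we have $z=\pm(\sum_g\theta_{g,n})b_1\cdots b_n$.

Let $T=(\bF_q^\times)^{2n}$, with coordinates $\psi_l,\psi'_l$. It acts on the tower over $X$, scaling $a_{g,l}$ by $\psi_l$ and $b_l$ by $\psi'_l$. Homogeneity of the gerbes determines its characters on the other torsors and on the bands. In these characters every $\psi_l$ and $\psi_l'$ has exponent $0$ or $-1$. For $\theta_{g,l}$, $y_{g,l}$ and $y$ they are the inverses of
\[
\psi'_1\cdots\psi'_l\,\psi_{l+1}\cdots\psi_n,\qquad\psi'_1\cdots\psi'_{l-1}\,\psi_{l+1}\cdots\psi_n,\qquad\psi'_1\cdots\psi'_{n-1}.
\]

The map $X_1\to X$ has a section, given by $a_{g,l}=x_{g,l}$ and $\xi_{g,l}=x_{g,0}$. So $\RG(X)\to\RG(X_1)^T$ is split injective.

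For the other two steps we need lower bounds on the degrees of certain cones. Filtering by forms on $X_0$ reduces such a bound to relative Hodge cohomology over $X_0$. Since $X_0$ is smooth, we may then check it on the fibers $B_3\to B_2\to B_1$ over a $k$-point. There we use Lemma \ref{hodge}, and we denote the generators by the letters above.

A non-empty sum of fewer than $f$ powers of $p$ is not divisible by $q-1$. So if $\psi_l$ or $\psi'_l$ occurs in a $T$-invariant monomial of degree $\le m$, it occurs with both signs. Hence an invariant monomial containing some $\theta_{g,l}$ has degree $\geq m$. The only invariant monomials of degree $<m$ that do not come from $B_1$ are
\begin{equation}\label{monomials}
y_{g,l}\,b_1\cdots b_{l-1}\,a_{g_{l+1},l+1}\cdots a_{g_n,n}\qquad\text{and}\qquad y\,b_1\cdots b_{n-1}.
\end{equation}
Here all factors have degree one and a common index $s$.

The transgression of a monomial of the first kind is
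\[
\pm\theta_{g,l}\,b_1\cdots b_l\,a_{g_{l+1},l+1}\cdots a_{g_n,n}
\]
plus a term involving $\theta_{g,l-1}$. The products of the $a$'s that occur here are linearly independent on $B_1$. To see this, restrict to the locus where the $\xi_{g,l}$ are trivial, over which the gerbes split. Looking at the largest $l$ in a linear combination now shows that the transgression is injective modulo $H^*_{\Hdg}(B_1)$. Therefore the cone of $\gr\RG(X_1)^T\to\gr\RG(X_2)^T$ lies in degrees $\geq m$.

Let $Q$ be the cone of $\RG(X_2)^T\to\RG(X_3)^T$. The trivialization $y$ gives relative classes $y^{[s]}$ of degree one. The invariant parts of $y^{[s]}b_1^{[s]}\cdots b_{n-1}^{[s]}$ define a map $\bigoplus_sk(\epsilon(s))[-n]\to Q$ with boundary $\pm(z^{[s]})_s$. By (\ref{monomials}), on each fiber these classes form a basis of the invariant relative cohomology in degrees $\le n$. Since $X$ is connected, the cone of this map has graded pieces in degrees $\geq m$. This proves $(*)$ with $X'=X_3$.

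Finally, consider the product of copies of $X$ indexed by $c\in\bF_q^\times$. Apply $(*)$ successively to the symbols $\sum_cc\cdot\mathrm{pr}_c^*z_\nu$. The cohomology of the product has the direct summand $\bigoplus_c\oRG(X)$. In it, the component of index $s$ of our symbol is $(c^{p^s}z_\nu^{[s]})_c$. The characters $c\mapsto c^{p^s}$ are distinct, so $K$ is a direct summand of the resulting cone.
\end{proof}

\section{A relation in the cohomology of Heisenberg groups}\label{s:heisenberg}

Let $C$ be either $\Spec W$ or a smooth projective curve over $W$. Let $D$ be a small gauge on $C$ with a map $L(\epsilon)\to D$ from a small constant gauge. Let $D^+$ be $D$ with the $\bF_q$-action twisted so that $(D^+)^{[s]}=D^{[s-1]}$. Choose types $\epsilon_1,\dots,\epsilon_{p-1}$ such that $L(\epsilon_l)$ and $D^+\otimes L(\epsilon_l)$ are small, and put $a=\sum_l\epsilon_l(0)$.

Let $\cY_D\to C$ be the stack classifying
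\begin{itemize}
\item a $G_D$-torsor $\kappa$, torsors $v_l$ of type $\epsilon_l$, and a torsor $\xi$ of type $0$;
\item trivializations of the gerbes $\kappa^+v_l$ and $\beta x-\xi x$.
\end{itemize}
Here $\kappa^+$ is $\kappa$ viewed as a $G_{D^+}$-torsor, $x$ is the induced torsor of type $\epsilon$, and $\beta x$ is its Bockstein gerbe. Put
\[
\rho=\xi\,x\,v_1\cdots v_{p-1}=\beta(x)\,v_1\cdots v_{p-1}\in H^{p+1}(\cY_D,\Fil^{a+\epsilon(0)}).
\]
The torsor $\kappa$ maps each $D^{[s]}$ horizontally to the first de Rham cohomology of $\cY_D$ relative to $C$.

\begin{lm}\label{relation}
For every local section $e$ of $D^{[-1]}$, the class $\beta(\kappa(Fe))\,v_1\cdots v_{p-1}$ vanishes in the cohomology of $\Fil^a$ relative to $C$.
\end{lm}

\begin{proof}
Work over an affine open of $C_0$. The class $\kappa(e)$ is a $\bG_a$-torsor on the relative crystalline site. It therefore turns representations of $\bG_a$ into crystals. Let $J_b$ be the representation on polynomials of degree $\le b$.

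Since $\kappa(e)v_l=0$, the class $v_l$ lifts along $J_1\to\cO$ to a class with coefficients in $J_1\otimes\Fil^{\epsilon_l(0)}$. So $v_1\cdots v_{p-1}$ lifts along the leading coefficient map $J_{p-1}\to\cO$. It is therefore killed by the class of the extension
\[
0\to\cO\to J_{p-1}\xrightarrow{d/dt}J_{p-1}\to\cO\to0 .
\]
Up to sign, this extension is given by the Witt cocycle $((t+t')^p-t^p-t'^p)/p$ (compare Kraines \cite{Kr}). Its class is thus the Witt vector Bockstein of $\kappa(e)$. By \cite[\S3.3]{Pe} that operation is Frobenius followed by $\beta$, so the class is $\pm\beta(\kappa(Fe))$.
\end{proof}

\begin{lm}\label{nonzero}
Let $C=\Spec W$ and $D=L(\epsilon)$.
\begin{enumerate}
\item If $\epsilon(-1)=0$ and $\epsilon(0)=1$, then $\rho$ is non-zero in Hodge cohomology and maps to zero in $H^{p+1}(\cY_D,\Fil^a)$.
\item If $\epsilon(-1)=1$, then $\rho$ is non-zero in $\gr^{a+\epsilon(0)}H^{p+1}_{\dR}$.
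\end{enumerate}
\end{lm}

\begin{proof}
The vanishing in (1) is Lemma \ref{relation}. For the non-vanishing we apply Lemma \ref{hodge}(3) to all the gerbes at once. Call their generators $y_l$ and $y$.

The group $(\bF_q^\times)^p$ acts, scaling $x$ and $y$ by $\psi$, and $v_l$ by $\psi_l$. The generator $y_l^{[s]}$ has character $\psi^{p^{s-1}}\psi_l^{p^s}$. A monomial of degree $p$ with the character $\psi\psi_1\cdots\psi_{p-1}$ of $\rho$ must involve each index $l$. Comparing the exponents of $\psi$ leaves only
\[
x^{[0]}\textstyle\prod v_l^{[0]},\qquad y^{[0]}\prod v_l^{[0]},\qquad x^{[-1]}\prod y_l^{[0]},\qquad y^{[-1]}\prod y_l^{[0]}.
\]
The first two have the weight $a+\epsilon(0)$ of $\rho$. The last two have weight $a+p\epsilon(-1)$, which is different in both cases.

The first monomial comes from the base. The second transgresses to $(\beta x-\xi x)\prod v_l$, which is not a multiple of $\rho=\xi x\prod v_l$ by Lemma \ref{hodge}(2). So $\rho\ne0$ in Hodge cohomology. In case (2) none of the four monomials has smaller weight than $\rho$, so no Hodge-to-de Rham differential hits $\rho$.
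\end{proof}

\section{Covers of curves}\label{s:curves}

Let $C$ be a connected smooth projective curve over $W$, and let $\pi:X\to C$ be a map from an admissible stack. Let $\cF$ be one of the complexes $\Omega_{X_0}^{\geq w}$ or $\Omega_{X_0}^{\le w}$. We view $R^d\pi_*\cF$ as a coherent sheaf on $C_0$, with a function acting through its $p$th power. The Leray spectral sequence gives an injection
\begin{equation}\label{leray}
H^1(C_0,R^d\pi_*\cF)\hookrightarrow H^{d+1}(X_0,\cF).
\end{equation}
Let $\zeta$ be a torsor on $C$ whose type vanishes at $-1$. Write $\bar\zeta\in H^1(C_0,\cO)$ for the Hodge class of $\zeta^{[-1]}$. Then $\zeta^{[0]}=F(\bar\zeta)$. So for $\rho\in H^d(X_0,\cF)$, the product $\zeta\rho$ is the image of $\bar\zeta\rho$ under (\ref{leray}).

\begin{lm}\label{cover}
Let $\Sigma\subset C_0$ be finite and non-empty. Let $\cN$ be a direct sum of line bundles of positive degree on $C_0$, with a section $\nu$. Let $\cQ$ be a vector bundle on $C_0$ with a section $\eta\neq0$. Let $\epsilon,\epsilon'$ be non-zero types with values in $\{0,1\}$ that vanish at $-1$.

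Then there is a finite cover $C'\to C$ by a smooth projective $W$-curve, \'etale over $\Sigma$, with torsors $\zeta,\zeta'$ of types $\epsilon,\epsilon'$ such that
\[
(\bar\zeta-\bar\zeta')\nu=0\ \text{ in }H^1(C'_0,\cN),\qquad\bar\zeta\eta\neq0\ \text{ in }H^1(C'_0,\cQ).
\]
Given a coherent sheaf $\cR$ on $C_0$, we can also arrange the following. The torsors and the first equality already exist on an intermediate smooth cover $C''$, and the pullback $H^1(C''_0,\Omega^1\otimes\cR)\to H^1(C'_0,\Omega^1\otimes\cR)$ is zero.
\end{lm}

\begin{proof}
Put $G=G_{L(\epsilon)}\times G_{L(\epsilon')}$, with tautological torsors $\zeta,\zeta'$ on $BG$. The class $(\bar\zeta-\bar\zeta')\nu$ defines an $\cN$-torsor over $C_0\times BG_0$. Choose $e\geq0$ such that $\cQ$ is an iterated extension of line bundles of degree $\le e$. Let $\cO_{\le e}$ be the bundle of functions of degree $\le e$ on the torsor.

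We claim that $\bar\zeta\eta\neq0$ in $H^1(C_0\times BG_0,\cQ\otimes\cO_{\le e})$. Since the types are non-zero, $G_0$ is connected. So $\bar\zeta$ and $\bar\zeta'$ are homomorphisms from its two factors to $\bG_a$ whose images contain $\alpha_p$. Hence $\bar\zeta\neq0$ on the subgroup $Z=\{\bar\zeta=\bar\zeta'\}$. Over $C_0\times BZ$ the torsor has a section, which splits $\cO\to\cO_{\le e}$. This proves the claim. By Lemma \ref{approx}, the class remains non-zero on some smooth projective curve $C_1\to C\times BG$ that is \'etale over $\Sigma$.

We now trivialize the torsor in characteristic $p$, one summand $N$ of $\cN$ at a time. Let $d>e$ be a large power of $p$. Let $\alpha$ be a section of $N^{d-1}$ with no zero over $\Sigma$. The map $t\mapsto t^d+\alpha t$ sends our $N$-torsor to an $N^d$-torsor, which is trivial. The preimage of a section is a cover of degree $d$, with local equation $t^d+\alpha t=c$. It is \'etale where $\alpha\neq0$. For a general section it is also smooth over the finitely many zeros of $\alpha$.

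A generically \'etale map of smooth proper curves lifts over any given lift of its target. Indeed, the obstructions lie in $H^1$ of a torsion sheaf. Lifting our covers in turn gives $C''$.

Apply the construction once more, to the trivial torsor under a line bundle of very large degree, to get $C'$. Then $H^0(C'_0,\cR^\vee)=H^0(C''_0,\cR^\vee)$. The trace on this space is multiplication by $d$, so it vanishes. By Serre duality this is the assertion about $\cR$.

Finally, over $C_{1,0}$ the quotient $\cO_{C'_0}/\cO_{\le e}$ is filtered by inverses of products of more than $e$ line bundles of positive degree from $C_0$. Its tensor product with $\cQ$ has no sections. So $\bar\zeta\eta$ remains non-zero on $C'_0$.
\end{proof}

\section{Raising the filtration in low weights}\label{s:low}

\begin{lm}\label{shimura}
There are a connected smooth projective curve $C$ over $W$, a small gauge $E$ on $C$, and a map $L(\delta_{-1})\to E$ with the following properties. The map splits over a dense open subset of the formal curve. The bundle $\Fil^1E^{[-1]}$ is a sum of line bundles of positive degree.
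\end{lm}

\begin{proof}
Take a Shimura curve with good reduction attached to a totally real field of degree $f$ in which $p$ is inert. By \cite{Ca} it carries a one-dimensional $p$-divisible $W(\bF_q)$-module of height two, whose supersingular locus is finite and non-empty. Let $E'$ be the gauge of its $p$-torsion. Twist the $\bF_q$-action so that the only non-zero $\Fil^1$ is the line bundle $\omega=\Fil^1E'^{[-1]}$.

Over the formal ordinary locus, the connected subgroup gives a rank one quotient of $E'$. It differs from $L(\delta_{-1})$ by an \'etale local system. Choose a connected separable cover of the special fiber that trivializes this local system and has at least two supersingular points. Let $C$ be a lift of this cover.

On the ordinary locus of $C$ we get a surjection $\lambda:E'\to L(\delta_{-1})$. It trivializes $\omega$ there. Since $\lambda$ commutes with $V^f$, the trivializing section is a $(q-1)$st root of the Hasse invariant. So $\lambda$ identifies $\omega$ with $\cO(S)$, where $S$ is an effective divisor whose support is the supersingular locus.

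Write $S=S'+S''$, with both summands non-zero and of disjoint supports. Glue two copies of $E'\oplus L(\delta_{-1})$, over the complements of $S'$ and of $S''$, by $(e,l)\mapsto(e,l+\lambda e)$. This defines $E$. The two $L(\delta_{-1})$-coordinates identify $\Fil^1E^{[-1]}$ with $\cO(S')\oplus\cO(S'')$.
\end{proof}

\begin{pr}\label{low}
Let $w\in\{0,1\}$. There is an admissible stack $X$ with classes $z,z'$ of degree $p+2$ and of types $\gamma+w\delta_0$ and $\gamma+(w+1)\delta_0$, with the following properties. Each is a product of torsors, one of which has type $0$. They have the same image in $H^{p+2}_{\dR}(X_0)$, and this image does not lie in $\Fil^{w+2}$.
\end{pr}

\begin{proof}
Apply Section \ref{s:heisenberg} to $D=E\otimes L(w\delta_0)$, with $\epsilon=\delta_{-1}+w\delta_0$ and all $\epsilon_l=0$. We get $\pi:\cY_D\to C$ and a class $\rho$. Let $\cR^d$ be the relative de Rham cohomology sheaves on $C_0$.

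Put $\cN=\Fil^1D^{[-1]}$, and let $\nu$ be its section coming from $L(\epsilon)$. The map
\[
D^{[0]}\to\cR^{p+1},\qquad e\mapsto\beta(\kappa(e))\,v_1\cdots v_{p-1}
\]
is horizontal. By Lemma \ref{relation} and (\ref{conj}) it factors through $F^*\cN$. So we obtain a map $\cN\to(\cR^{p+1})^\nabla$ that sends $\nu$ to the image of $\rho$.

Let $U=C_0\setminus\Sigma$ be an affine open over which $L(\epsilon)\to D$ splits. The splitting gives a map $(\cY_{L(\epsilon)})_0\times U\to(\cY_D)_0$ compatible with $\rho$. By Lemma \ref{nonzero}(2) there is a filtered map $\RG(\cY_{L(\epsilon)})\to k(w)[-p-1]$ sending $\rho$ to $1$. Together they give a map $R\pi_*\Omega^{\le w+1}|_U\to\Omega^\bullet_U[-p-1]$. On cohomology sheaves this is a map $R^{p+1}\pi_*\Omega^{\le w+1}|_U\to\cO_U$. By coherence it extends to
\[
R^{p+1}\pi_*\Omega^{\le w+1}\to\cQ:=\cO(b\Sigma),\qquad\rho\mapsto\eta:=1,
\]
for some $b\geq 0$. On any cover of $C$ that is \'etale over $\Sigma$, the same construction gives a map to the pullback of $\cQ$.

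Apply Lemma \ref{cover} with $\cR=\cR^p$ and the types $\delta_1+\delta_3$ and $\delta_0+\delta_1+\delta_3$. Put $X=\cY_D\times_CC'$, $z=\zeta\rho$ and $z'=\zeta'\rho$. Since $\bar\zeta\eta\ne0$, the class $z$ is non-zero in $H^{p+2}(X_0,\Omega^{\le w+1})$ by (\ref{leray}).

Over $C''_0$ there is an exact sequence
\[
\Omega^1\otimes\cR^p\to R^{p+1}\pi_*\Omega^\bullet\to(\cR^{p+1})^\nabla\to0 .
\]
The class $(\bar\zeta-\bar\zeta')\rho$ dies in $H^1$ of the last term, because $(\bar\zeta-\bar\zeta')\nu=0$. So it comes from $H^1(C''_0,\Omega^1\otimes\cR^p)$, and therefore vanishes over $C'_0$. Hence $z=z'$ in de Rham cohomology.
\end{proof}

\section{Raising the filtration in weights at least $p$}\label{s:high}

The form constructed next is pulled back from a Fermat variety along the residue map of a stratum of differentials on $\bP^1$. Over $\mathbb C$ these residue maps are studied in \cite{CGPT}. The relation between Fermat varieties and exterior powers of cyclic covers of $\bP^1$ is classical, see \cite{Te}.

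\begin{pr}\label{form}
There exist
\begin{itemize}
\item a connected smooth projective $W$-scheme $Y'$ of relative dimension $p+1$;
\item a morphism $\tau:Y'\to\bP^1$ that is smooth over all but finitely many points of $\bP^1_k$;
\item a gauge $D$ and torsors $\kappa_1,\dots,\kappa_p$ on $Y'$ as in Example \ref{symbols}(2),
\end{itemize}
such that the closed $p$-form $\sigma=\det(\kappa_1,\dots,\kappa_p)$ on $Y'_0$ has the following properties: $\tau^p\sigma$ is regular and $d\tau\wedge\sigma\neq0$.
\end{pr}

\begin{proof}
\emph{Step 1: exponents.} For $s\in\bZ/f$ put $N_0=1$, $N_{\pm1}=p$, and $N_s=p+1$ otherwise. Each integer $pN_s-N_{s+1}$ lies between $0$ and $p^2\le(p+2)(p-1)$. Write it as a sum of $p+2$ base $p$ digits $d_{i,s}$. For $s=0$ all digits vanish. For $s=-2$ the sum is $p^2$, and we take all digits non-zero. Then the numbers $\alpha_i=\sum_{s\geq0}d_{i,s}p^{-s-1}$ lie in $(0,1)$ and satisfy
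\[
\textstyle\sum_{i=1}^{p+2}\{p^s\alpha_i\}=N_s .
\]
Their least common denominator $\ell$ divides $q-1$.

\emph{Step 2: a multivalued form.} On the hyperplane $\Pi=\{\sum w_i=0\}\subset\bP^{p+1}$ consider $\omega=\prod w_i^{\alpha_i-1}\cdot\Omega$, where $\Omega$ is the homogeneous volume form. It has degree zero since $\sum\alpha_i=1$. As a logarithmic form it vanishes to order $\alpha_i>0$ along $w_i=0$. So any single-valued pullback of $\omega$, under a rational map from a smooth scheme, is regular.

Let $U\subset\bP^{p+1}$ be the locus where $x_1,\dots,x_{p+2}$ are distinct and non-zero, normalized by $x_{p+2}=1$. Put $h(y)=\prod(y-x_i)$. Since $\sum_ix_i^a/h'(x_i)=0$ for $0\le a\le p$, we get a map
\[
\pi:U\to\Pi,\qquad w_i=x_i/h'(x_i).
\]
The vector field $\sum x_j^{a+1}\partial_j$ sends $\log w_i$ to $P_a(x_i)$, where $P_a(y)=(a-p)y^a+\cdots$ does not depend on $i$. Taking $a=1,\dots,p-1,p+1$ shows that $d\pi$ has rank $p$ in characteristic $p$. Hence $\pi^*\omega\neq0$ on $U_0$.

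Let $Y=\overline M_{0,p+4}$ be the compactification of $U$ by iterated blow-ups of $\bP^{p+1}$. It has two kinds of boundary divisors:
\begin{itemize}
\item $E_I$ for $2\le|I|\le p+2$, where the $x_i$ with $i\in I$ collide;
\item $E^0_I$ for $1\le|I|\le p+1$, where they tend to $0$.
\end{itemize}
We claim that on $Y_0$ the logarithmic form $\pi^*\omega$ vanishes along all of them, except possibly the $E_I^0$ with $|I|=2$.

For $i\in I$ and $j\notin I$, the order of $w_i/w_j$ is $1-|I|$ along $E_I$ and $2-|I|$ along $E^0_I$. If this order is non-zero, the divisor maps into the boundary of $\Pi$, and the claim holds for it. There remains $E_I$ with $|I|=p+2$. Its open part parametrizes $p+2$ distinct points up to affine transformations, and there $\pi$ is given by $w_i=1/h'(x_i)$. Now $\sum x_i^pw_i=0$, so $\sum x_i^p\,dw_i=0$ in characteristic $p$. Thus $\pi^*\omega$ restricts to zero on this divisor. This proves the claim. Let $B$ be the union of the divisors along which we have shown vanishing.

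\emph{Step 3: the function $\tau$.} The $\mathbb Q$-divisor
\[
\tfrac{4}{(p+2)(p+1)}\textstyle\sum_{i<j}\{x_i=x_j\}-\tfrac1{p+2}\sum_i\{x_i=0\}
\]
on $\bP^{p+1}$ has degree $1$. Its total transform has negative coefficient along each $E^0_I$ with $|I|=2$. Subtract small multiples of the exceptional divisors to make it ample. Then multiply by a large, sufficiently divisible multiple of $p$, and add the boundary. We obtain a very ample divisor $A=\sum n_HH$ supported on the boundary, with all $n_H\equiv1\bmod p$, and with $n_H<0$ for $H\not\subset B$.

Let $\phi$ be a general section of $\cO(A)$, viewed as a rational function. Its divisor is $R-A$, where $R$ is smooth and transversal to the boundary. Its poles lie in $B$, and $d\phi\wedge\pi^*\omega\neq0$ on $Y_0$. All residues of $d\log\phi$ are non-zero. So the zero locus of this logarithmic form is proper and contained in the affine variety $U_0$. It is therefore finite.

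Let $N$ be a multiple of $\ell$, prime to $p$, with $N>p\ell\max n_H$. Normalize $Y$ in the field generated by $N$th roots of $\phi$, of the $x_i$, and of the $x_i-x_j$. The result is log \'etale over $(Y,R+\partial Y)$. A projective subdivision of its fan gives a smooth projective $Y'$ on which $\tau=\phi^{1/N}$ is a morphism. The form $d\log\tau$ has finitely many zeros, so $\tau$ is smooth over almost all points.

On $Y'_0$ the form $\pi^*\omega$ is single-valued and regular. The poles of $\tau$ lie over $B$. By the choice of $N$, the logarithmic form $\tau^p\pi^*\omega$ vanishes along every divisor over $B$. So it is regular.

\emph{Step 4: the torsors.} Let $U'\subset Y'$ be the preimage of $U$. Let $Z\to U'$ be the smooth projective family of curves $z^\ell=\prod(y-x_i)^{\ell\alpha_i}$. It has sections $P$ over $y=\infty$ and $P'$ over $y=0$. Let $\chi$ be the character by which $\mu_\ell$ acts on $z$. The $\chi^{p^s}$-part of $H^1_{\dR}(Z/U')$ has rank $p$, and its $\Fil^1$ has rank $p+1-N_s$. In particular these $f$ characters are distinct. The $\chi$-part has the basis $y^az\,dy/h(y)$, $0\le a<p$.

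Let $J$ be the abelian subscheme of the Jacobian on which $\mu_\ell$ acts by faithful characters. Then $\ell$ times the corresponding idempotent defines an equivariant map $Z\to J$. No proper non-empty subsum of the $\alpha_i$ is an integer. So the local monodromy of $J$ along each boundary divisor of $Y$ has order dividing $\ell$ (see \cite{DM}), and it becomes trivial on $Y'$.

Hence $J$ extends to the generic fiber of $Y'$ by \cite{Gr}. An abelian scheme on a smooth $W$-scheme extends across a closed subset of the special fiber that has codimension $\ge2$ in the total space \cite{VZ}. So $J$ extends to $Y'$. Its sections extend too, since $Y'$ is regular.

Let $G_D$ be the direct factor of $J[p]$ on which $\bF_p[\mu_\ell]$ acts through $\chi:\bF_p[\mu_\ell]\to\bF_q$. The weights of $\Lambda^pD$ are the numbers $p+1-N_s$. So after a finite \'etale cover of $Y'$ we have $\Lambda^pD\simeq L(\delta_{-1}+p\delta_0+\delta_1)$. Multiplication by $p$ gives a $G_D$-torsor $\kappa$ on $J$. Put $\kappa_1=\dots=\kappa_{p-1}=P^*\kappa$ and $\kappa_p=P'^*\kappa$.

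\emph{Step 5: $\sigma$ is a non-zero constant multiple of $\pi^*\omega$.} We compare two $p$-forms on the fiber power $Z^p$ over $U'$. The first is
\[
\sigma_1=\det(\mathrm{pr}_1^*\kappa,\dots,\mathrm{pr}_p^*\kappa),
\]
defined modulo $p$. The second, $\sigma_2$, is the pullback of $\omega$ along $w_i=\prod_l(y_l-x_i)/h'(x_i)$. It is defined over $W$. Both are eigenforms of $\mu_\ell^p$ with character $(\chi,\dots,\chi)$. Such a form is determined by its restriction to the fibers, since this character does not occur in relative forms of degree $<p$.

On the fibers, $\sigma_1$ is a global generator of $\Lambda^pH^1_{\dR}(J/Y')_\chi$ modulo $p$. The form $\sigma_2$ restricts to a unit times
\[
\textstyle\prod_{l<l'}(y_l-y_{l'})\prod_lz_l\,dy_l/h(y_l),
\]
which generates the same line bundle over $U'$. This generator is horizontal, because $\sigma_2$ is closed. In characteristic zero a non-zero horizontal section of a line bundle has no zeros or poles. So it generates the line bundle over all of $Y'$.

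Hence $\sigma_1=c\,\sigma_2$ with $c\in k^\times$. Restricting to the section $(P,\dots,P,P')$ gives $\sigma=c'\pi^*\omega$ with $c'\in k^\times$.
\end{proof}

\begin{cor}\label{high}
There is a connected smooth projective $W$-scheme $X$ over $Y'$, with torsors $\zeta,\zeta'$ of types $\delta_3$ and $\delta_0+\delta_3$, such that $\zeta\sigma=\zeta'\sigma$ in $H^{p+1}(X,\Fil^p)$ and $\zeta\sigma\neq0$ in $H^{p+1}_{\dR}(X_0)$.
\end{cor}

\begin{proof}
Put $\cN=\cO_{\bP^1}(\infty)$ and $\nu=1$. As $\tau^p\sigma$ is regular, $g\mapsto g^p\sigma$ defines a map $\cN\to R^p\tau_*\Omega^{\geq p}$.

Let $\cP$ be the $p$th relative de Rham cohomology of $\tau$. Choose a finite non-empty set $\Sigma$ outside which $\tau$ is smooth, $\cP$ is locally free, and $F^*(\cP^\nabla)$ is a subbundle of $\cP$. A general fiber of $\tau$ is liftable of dimension $p$. So its global $p$-forms inject into its de Rham cohomology \cite{DI}. Hence $\sigma$ gives a non-zero section $\eta$ of $\cP^\nabla$.

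Extend $\cP^\nabla$ across $\Sigma$ to a vector bundle $\cQ$ that receives a map from $R^p\tau_*\Omega^\bullet$. By Cartier descent, the formation of $\cP^\nabla$ outside $\Sigma$ commutes with separable covers. So on any cover that is \'etale over $\Sigma$, the corresponding direct image maps to the pullback of $\cQ$.

Apply Lemma \ref{cover}. The scheme $Y'\times_{\bP^1}C'$ is smooth over $W$, and both assertions hold on it by (\ref{leray}). Take a component on which $\zeta\sigma\neq0$.
\end{proof}

\section{Liftable varieties with a prescribed differential}\label{s:assembly}

\subsection{Joining the steps.}
Let $i,j,r$ satisfy condition (c) of Theorem \ref{main}, and take $n=i+j$.

For $b\le a\le n$, a \emph{$(b,a)$-link} is an admissible stack $X_a$ with classes $z_a\in H^m(X_a,\Fil^a)$ and $z'_a\in H^m(X_a,\Fil^{a+1})$ such that
\begin{itemize}
\item $z_a$ and $z'_a$ have the same image in $H^m(X_a,\Fil^b)$;
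\item their common image in $H^m_{\dR}$ does not lie in $\Fil^{a+2}$;
\item $z_a$ is a symbol of weight $a$, and $z'_a$ is a symbol of weight $a+1$ if $a<n$.
\end{itemize}

Multiply the classes of Proposition \ref{low} and Corollary \ref{high} by tautological torsors of types $0$ and $\delta_0$ on classifying stacks. By the K\"unneth formula and Example \ref{symbols} we obtain
\begin{enumerate}
\item an $(a,a)$-link for $0\le a\le m-p-2$, from Proposition \ref{low} with $w=0$;
\item an $(a-1,a)$-link for $1\le a\le m-p-1$, from Proposition \ref{low} with $w=1$;
\item an $(a,a)$-link for $p\le a\le n$, from Corollary \ref{high}.
\end{enumerate}

For $i\le p-1$ we also apply Lemma \ref{nonzero}(1) with $\epsilon=\delta_0+\delta_1$. Take $\epsilon_l=\delta_0$ for $l\le i$ and $\epsilon_l=0$ otherwise, and then add $\delta_{-1}+\delta_3$ to $\epsilon_1$. After multiplying by torsors of type $0$ we obtain
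\begin{enumerate}
\item[(4)] a symbol of weight $i+1$ that is non-zero in Hodge cohomology and maps to zero in $H^m(\Fil^i)$.
\end{enumerate}

\begin{pr}\label{stack}
There is an admissible stack on which $d_r^{i,j}\neq0$.
\end{pr}

\begin{proof}
If $r=1$ and $i\le p-1$, the symbol (4) is a non-zero element in the image of $d_1^{i,j}$.

Suppose next that $i\geq p$, or that $i\le p-2$ and $r\geq2$. In the second case (c) says that $i+r-1\le m-p-1$ or $m\geq2p$. In all these cases, (1)--(3) provide an $(i,a)$-link for every $a$ with $i\le a<i+r$.

Represent each $\oRG(X_a)$ by a filtered complex of vector spaces, and $z_a,z'_a$ by cocycles. Let $K$ be obtained from $\bigoplus_a\oRG(X_a)$ by adjoining generators $c_a$ of degree $n$ and weight $a$, with
\[
dc_i=z_i,\qquad dc_a=z_a-z'_{a-1}\quad(a>i).
\]
The right sides are symbols on $\prod X_a$, and $\bigoplus\oRG(X_a)$ is a direct summand of $\oRG(\prod X_a)$. By Proposition \ref{cone} it suffices to show that $d_r^{i,j}\neq0$ on $K$.

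Choose cochains $e_a\in\Fil^i$ with $de_a=z'_a-z_a$, and put $c=\sum_a(c_a+e_a)$. Then $dc=z'_{i+r-1}\in\Fil^{i+r}$, so $c$ defines an element of $E_r^{i,j}$. If $d_r$ killed it, some $c'\in c+\Fil^{i+1}$ would satisfy $dc'\in\Fil^{i+r+1}$.

Choose functionals $\lambda_a$ on the degree $m$ part of $\oRG(X_a)$ that kill coboundaries and $\Fil^{a+2}$, with $\lambda_a(z_a)=\lambda_a(z'_a)=1$. Their sum $\lambda$ kills $\Fil^{i+r+1}$. On the other hand, $\lambda(dc')$ is the coefficient of $c_i$ in $c'$, which is $1$. This is a contradiction.

There remains the case $i=p-1$, $r\geq2$. Let $z'_{p-1}$ be the symbol (4), on a stack $X_{p-1}$, and write $z'_{p-1}=de_{p-1}$ with $e_{p-1}\in\Fil^{p-1}$. For $p\le a<i+r$ take the links (3), so that we may choose $e_a\in\Fil^p$. Define $K$ and $c$ as above, omitting the generator $c_{p-1}$. Again $dc\in\Fil^{i+r}$.

Suppose that $c'\in c+\Fil^p$ and $dc'\in\Fil^{i+r+1}$. Let $\mu$ be the coefficient of $c_p$ in $c'$. The component of $dc'$ on $X_{p-1}$ shows that $(1-\mu)z'_{p-1}$ vanishes in Hodge cohomology. So $\mu=1$. Applying $\sum_{a\geq p}\lambda_a$ to $dc'$ gives $\mu=0$, a contradiction.
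\end{proof}

\subsection{Proofs of the main results.}\label{ss:end}
Now $k$ is again an arbitrary perfect field of characteristic $p$.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (b) implies (a). By \cite{DI} and Theorem \ref{vanishing}, (a) implies (c).

Assume (c). Proposition \ref{stack} and Lemma \ref{approx} give a connected smooth projective scheme of relative dimension $m=i+j+1$ over $W(\overline{\bF}_p)$ with $d_r^{i,j}\neq0$. Apply Greenberg's approximation theorem to the Hilbert scheme. It replaces this scheme, without changing the geometric special fiber, by one defined over the Witt vectors of a finite field.

Take the Weil restriction to $\bZ_p$ and base change to $W(k)$. The geometric special fiber is a product with the previous one as a factor, so it still has $d_r^{i,j}\neq0$. Finally, cut down to relative dimension $m$ by smooth hypersurface sections of large degree, using \cite{Po} if $k$ is finite. As in the proof of Lemma \ref{approx}, restriction is $m$-pure. This proves (b).
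\end{proof}

\begin{proof}[Proof of Corollary \ref{page}]
In dimension $N$, Serre duality identifies $d_r^{i,j}$, up to sign, with the transpose of $d_r^{N-i-r,N-j+r-1}$. So we may assume $i+j\le N-1$. In this range, products with projective spaces show that $d_r^{i,j}$ occurs in dimension $N$ exactly when (c) holds.

Let $N<2p$ and $r\geq N-p+2$. Then $j\geq r-1$ forces $i\le p-2$. Also $j\le p+r-3$ and $i+j\le2p-2$. So (c) fails. On the other hand $d_{N-p+1}^{p-1,N-p}$ satisfies (c). For $N\geq2p$ the differential $d_N^{0,N-1}$ satisfies (c), and $d_r=0$ for $r>N$ for degree reasons.
\end{proof}

\end{document}
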